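\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ray}{\mathscr{R}}
\newcommand{\Qd}{\mathbf{Q}}
\newcommand{\Mon}{\mathsf{M}}
\newcommand{\QNF}{\operatorname{QNF}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Quasinormal modes of a Kerr black hole in the extreme limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
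In this paper, we determine the limit of the quasinormal spectrum of a Kerr black hole as its rotation becomes extreme. The result holds away from the imaginary axis, for every azimuthal number and every integer spin, gravitational perturbations included. The limit consists of the quasinormal frequencies of the extreme black hole and of a half-line issuing from the superradiant threshold. In particular, we prove the existence of the zero-damped modes predicted in the physics literature and obtain their asymptotics. Our main tool is to treat the almost double horizon as an asymptotically flat end, uniformly in the surface gravity.

\medskip
\noindent\textsc{Résumé.} Nous déterminons, hors de l'axe imaginaire, la limite du spectre quasi-normal d'un trou noir de Kerr dont la rotation devient extrême. Elle est formée des fréquences du trou noir extrême et d'une demi-droite issue du seuil de superradiance. Nous démontrons en particulier l'existence des modes d'amortissement nul.
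\end{abstract}

\maketitle

\section{Introduction}

A perturbed black hole rings at certain complex frequencies, called quasinormal. Their mathematical theory is well developed when the horizons have positive surface gravity: see~\cite{Dyatlov,Vasy} for Kerr--de Sitter black holes and~\cite{GWKerr,Stucker} for subextreme Kerr black holes.

As the rotation of a Kerr black hole approaches its maximal value, the surface gravity $\kappa$ tends to zero and the spectrum is expected to degenerate. Take the mass equal to $1$ and let $m$ be the azimuthal number. Using the matched expansions of~\cite{TP}, Detweiler~\cite{Detweiler} predicted in 1980 that quasinormal frequencies accumulate at the \emph{real} point $m/2$. In its later form~\cite{GA,Cardoso,Hod,Yang}, the prediction is that the spectrum splits in two. ``Damped'' modes keep a finite decay rate, whilst ``zero-damped'' modes satisfy
\begin{equation}\label{eq:lore}
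\omega\approx \frac m2-i\kappa\Bigl(n+\frac12+\nu\Bigr),\qquad n=0,1,2,\dots,
\end{equation}
where $\nu$, which is real or purely imaginary, depends on the angular mode. Numerical computations~\cite{CL} indicate that these modes condense on a branch cut of the extreme Green function. The end point of this cut is the source of the non-axisymmetric horizon instability~\cite{CGZ,Gajic}.

The rigorous results of this kind that we know of concern spherically symmetric black holes. Gajic and Warnick~\cite{GWERN} constructed the quasinormal frequencies of extreme Reissner--Nordstr\"om in a sector and obtained them as limits of subextreme ones. Joykutty~\cite{Joykutty} and Hintz~\cite{Hintz} proved the existence of zero-damped scalar modes on Reissner--Nordstr\"om--de Sitter backgrounds, the latter locating all frequencies of size $O(\kappa)$. For rotating extreme black holes, one has the mode stability of extreme Kerr~\cite{TdC}, conditional late-time asymptotics~\cite{Gajic} and, more recently, decay on slowly rotating extreme Kerr--Newman~\cite{FGW}. To our knowledge, the existence of zero-damped modes on Kerr has remained unproved, even for the wave equation.

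In this paper we settle this question for the Teukolsky equation of any integer spin, and we also describe the spectrum at distances of order $1$ from $m/2$. Our main results are Theorems~\ref{th:zdm}, \ref{th:ladder} and~\ref{th:limit}, formulated in Section~\ref{sec:full}. For fixed $m$, they say the following as $\kappa\to0$.
\begin{itemize}
\item In the quadrant $\{\Re\omega>0,\ \Im\omega<0\}$, the set of quasinormal frequencies, all angular modes taken together, converges. Its limit is the union of the frequencies of the extreme black hole and, if $m>0$, of the whole half-line $\Re\omega=m/2$.
\item For $m>0$ and each angular mode, the frequencies in a fixed neighbourhood of $m/2$ form exactly one sequence $(\omega_n)$. If $\nu$ is real, \eqref{eq:lore} holds with an error $o(\kappa)$ whenever $\kappa n\to0$. If $\nu$ is imaginary, as it is for the gravitational mode $\ell=m=2$, then $(\omega_n-m/2)/\kappa$ has \emph{no limit}. It approaches a closed curve surrounding the value given by~\eqref{eq:lore}, and goes round it periodically in $\log\kappa$.
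\item The frequencies remain spaced by $\kappa$ far down the half-line. Their position is given up to $o(\kappa)$ by the ratio of the two boundary values of the Wronskian of the extreme problem.
\end{itemize}

Our starting point is the idea behind Borthwick's scattering theory for Dirac fields on extreme Kerr--de Sitter~\cite{Borthwick}. In coordinates that rotate with it, a double horizon behaves like spacelike infinity. The potentials there are of Coulomb type, dilations provide a conjugate operator away from zero energy, and the angular operator frozen at the horizon reduces the problem to one dimension. We use this picture uniformly in $\kappa$. Complex dilations, in the manner of~\cite{AC}, give convergence away from the half-line. Real dilations describe the neighbourhood of $m/2$, which is the zero energy excluded from the Mourre estimate of~\cite{Borthwick}, and the frozen angular operator determines $\nu$.

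Two further arguments are needed, and both use the inner horizon. The first excludes large angular momenta uniformly in $\kappa$, by comparing two monodromies (Section~\ref{sec:away}). The second is an exact quantisation condition near the half-line (Section~\ref{sec:near}). It is an instance of the known principle that, when two regular singular points merge, their monodromy gives rise to the Stokes phenomenon; see~\cite{Glutsyuk,LR}. The model equation~\eqref{eq:model} is the one derived formally in~\cite{Detweiler}. A first order correction to~\eqref{eq:lore} was extracted from it in~\cite{Yang}, and similar oscillations were observed for charged fields in~\cite{DRS}.

\subsection{The Kerr metric}
In Boyer--Lindquist coordinates, the Kerr metric of mass $1$ is
\[
\frac{\Delta}{\Sigma}(dt-a\sin^2\theta\,d\varphi)^2-\frac{\Sigma}{\Delta}dr^2-\Sigma\,d\theta^2-\frac{\sin^2\theta}{\Sigma}\bigl((r^2+a^2)d\varphi-a\,dt\bigr)^2,
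\]
with $\Sigma=r^2+a^2\cos^2\theta$ and $\Delta=r^2-2r+a^2$. We set
\[
a=\sqrt{1-\eps^2},\quad 0\le\eps<1,\qquad x=r-1,\qquad\text{so that}\quad\Delta=x^2-\eps^2 .
\]
The event horizon is at $x=\eps$ and the inner horizon at $x=-\eps$. They merge in the extreme case $\eps=0$. The surface gravity and the angular velocity of the event horizon are
\[
\kappa=\frac{\eps}{2(1+\eps)},\qquad \Omega=\frac{a}{2(1+\eps)} .
\]

\subsection{The Teukolsky equation}
Throughout, the spin $s\in\Z$ and the azimuthal number $m\in\Z$ are fixed. Scalar, electromagnetic and gravitational fields correspond to $|s|=0,1,2$. The separated solutions $e^{-i\omega t+im\varphi}S(\theta)R(r)$ of the Teukolsky equation~\cite{Teukolsky} are obtained as follows. The function $S$ is an eigenfunction, with eigenvalue $\lambda$, of $\cA(a\omega)$, where
\[
\cA(c)=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{(m+s\cos\theta)^2}{\sin^2\theta}+s^2+\frac14+c^2\sin^2\theta-2mc+2sc\cos\theta
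\]
acts in $L^2(\sin\theta\,d\theta)$ with the usual regularity conditions at the poles. With $K=(r^2+a^2)\omega-am$, the function $R$ satisfies
\begin{equation}\label{eq:teuk}
\Delta^{-s}(\Delta^{s+1}R')'+\Bigl(\frac{K^2-2isxK}{\Delta}+4is\omega r-\lambda+\bigl(s+\tfrac12\bigr)^2\Bigr)R=0 .
\end{equation}
We pass to a frame that is regular on the future event horizon by writing
\[
R=\Delta^{-s}\exp\Bigl(-i\int\Bigl(\frac K\Delta-\omega\Bigr)dx\Bigr)\,y .
\]
As shown in Appendix~\ref{app:eq}, this gives
\begin{equation}\label{eq:main}
\boxed{\ \Delta y''+2\bigl((1-p)x+\sigma\bigr)y'+V(x)y=0,\ }
\end{equation}
where
\begin{equation}\label{eq:param}
\begin{gathered}
p=s+2i\omega,\qquad \sigma=-i(2\omega-am),\\
V=\omega^2\Delta+2\omega(2\omega+is)x+(p-\tfrac12)^2+4\omega^2+2i\omega\sigma-\lambda .
\end{gathered}
\end{equation}
For $\eps=0$, the number $i\sigma/2$ is the frequency in the co-rotating frame.

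Complex conjugation and $\theta\mapsto\pi-\theta$ exchange $(\omega,m)$ with $(-\bar\omega,-m)$. We therefore always assume $\Re\omega>0$, and we set
\[
\Qd=\{\Re\omega>0,\ \Im\omega<0\},\qquad \ray=\{\omega\in\Qd:\ \Re\omega=m/2\}.
\]
The half-line $\ray$ is empty if $m\le0$. For $\eps=0$ it corresponds to $\sigma<0$.

\section{Analytic framework}

\subsection{The angular operator}

\begin{lem}\label{lem:ang}
Let $C>0$. For $|c|<C$, the spectrum of $\cA(c)$ is discrete and lies within a bounded distance of $[0,\infty)$. For every large integer $L$, the eigenvalues with $\Re\lambda<L^2$, counted with algebraic multiplicity, are the roots of a monic polynomial $P_L(c,\cdot)$ whose coefficients are holomorphic in $|c|<C$. For real $c$, all eigenvalues are real and simple.
\end{lem}

\begin{proof}
The operator $\cA(0)$ is self-adjoint, with compact resolvent and eigenvalues $(\ell+\frac12)^2$, $\ell\ge\max(|m|,|s|)$. The difference $\cA(c)-\cA(0)$ is bounded and polynomial in $c$, and the spectrum of $\cA(c)$ lies within $\|\cA(c)-\cA(0)\|$ of that of $\cA(0)$. For large $L$ it therefore avoids the line $\Re\lambda=L^2$. The Riesz projection for the eigenvalues to the left of this line is holomorphic and of constant finite rank~\cite[Chapter~VII]{Kato}, and $P_L$ is the characteristic polynomial of $\cA(c)$ on its range. For real $c$ the operator is self-adjoint, and only one solution of the eigenvalue equation, up to a factor, is regular at $\theta=0$.
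\end{proof}

For real $c$ we list the eigenvalues in increasing order as $\lambda_\ell(c)$, $\ell\ge\max(|m|,|s|)$. Each $\lambda_\ell$ extends holomorphically to a neighbourhood of the real axis.

\subsection{Quasinormal frequencies}\label{sec:def}
It will be useful to regard~\eqref{eq:main} as a family of equations in which $\eps\ge0$, $\sigma$, $p$ and the polynomial $V$, of degree at most $2$, are free parameters. This family is stable under dilation and reflection:
\begin{equation}\label{eq:sym}
\begin{aligned}
x=\rho X:&\quad (\eps,\sigma,V)\longmapsto\bigl(\eps/\rho,\ \sigma/\rho,\ V(\rho\,\cdot)\bigr),\\
x=-X:&\quad (\eps,\sigma,V)\longmapsto\bigl(\eps,\ -\sigma,\ V(-\,\cdot)\bigr).
\end{aligned}
\end{equation}
Unless stated otherwise, solutions are considered on $\C\setminus(-\infty,\eps]$. We recall three facts from the classical theory of singular points~\cite[Chapters~5 and~7]{Olver}. The solutions $y_\infty$, $F$, $y_0$ below depend holomorphically on the coefficients of the equation, and their asymptotic expansions may be differentiated.

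\begin{enumerate}
\item[(a)] With the parameters~\eqref{eq:param}, there is a unique solution such that $y_\infty\sim e^{i\omega x}x^{4i\omega-1}$ as $x\to\infty$ in a sector around the ray $\arg x=\frac\pi2-\arg\omega$. This is the \emph{outgoing} solution. For any solution $y$ we write
\[
\cW[y]=(y\,y_\infty'-y'y_\infty)(1).
\]
\item[(b)] If $\eps>0$, the points $\pm\eps$ are regular singular, with exponents $0$ and $p\mp\sigma/\eps$. We put $\xi=p-\sigma/\eps$. With the parameters~\eqref{eq:param},
\begin{equation}\label{eq:xi}
\xi=s+i(\omega-m\Omega)/\kappa .
\end{equation}
The power series solution $F$ at $x=\eps$, normalised by $F(\eps)=1/\Gamma(1-\xi)$, extends to an entire function of $(\sigma,p,V)$. Unless it vanishes identically, it spans the solutions that are holomorphic at $\eps$.
\item[(c)] If $\eps=0$ and $\sigma\ne0$, the point $0$ is irregular singular, with formal solutions $1+O(x)$ and $e^{2\sigma/x}x^{2p}(1+O(x))$. For each determination of $\arg\sigma$, there is a unique solution $y_0$ that tends to $1$ as $x\to0$ in closed subsectors of $|\arg\sigma-\arg x|<3\pi/2$. It is already determined by this limit along one ray with $|\arg\sigma-\arg x|<\pi/2$.
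\end{enumerate}
The notation $y_0$ will refer to $|\arg\sigma|<\pi$. When $\Re\sigma<0$, we write $y_0^\pm$ for the solutions corresponding to $|\arg\sigma\mp\pi|<\pi/2$. Thus $y_0^+$ continues $y_0$ across $\ray$ from the left, and $y_0^-$ continues it from the right.

\begin{defi}
Let $\lambda$ be an eigenvalue of $\cA(a\omega)$. We call $\omega$ a \emph{quasinormal frequency attached to $\lambda$} in either of the following cases:
\begin{itemize}
\item $\eps>0$ and $y_\infty$ extends holomorphically to $x=\eps$;
\item $\eps=0$, $\sigma\notin(-\infty,0]$ and $\cW[y_0]=0$.
\end{itemize}
The set of quasinormal frequencies attached to some eigenvalue is denoted by $\QNF_\eps$.
\end{defi}

This is the usual definition by separation of variables~\cite{Leaver}, with the ingoing condition expressed as regularity on the future horizon. For $\eps=0$, the condition is continued analytically from the upper half-plane, with a cut along $\ray$. We will use the following case of the mode stability of extreme Kerr.

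\begin{thm}[{Teixeira da Costa~\cite[Theorem~1.2]{TdC}}]\label{th:TdC}
Let $\eps=0$, let $\omega>0$ be real with $\omega\ne m/2$, and let $\lambda$ be an eigenvalue of $\cA(\omega)$. Then $\cW[y_0]\ne0$.
\end{thm}

\subsection{The horizon as an asymptotic end}
We introduce a variable $\tau$ of Regge--Wheeler type, with $dx/d\tau=\Delta$, by
\[
x=x_\eps(\tau)=-\eps\coth(\eps\tau),\qquad x_0(\tau)=-1/\tau .
\]
Equation~\eqref{eq:main} becomes
\begin{equation}\label{eq:tau}
y_{\tau\tau}+2(\sigma-px)y_\tau+\Delta Vy=0 .
\end{equation}
Since $\Delta=\eps^2/\sinh^2(\eps\tau)$, we have
\begin{equation}\label{eq:flat}
|x|\le\eps+|\Re\tau|^{-1},\qquad |\Delta|\le|\Re\tau|^{-2}.
\end{equation}
These are the decay rates of an asymptotically flat end, as in~\cite{Borthwick}. Here they hold uniformly in $\eps$, and they survive a rotation of $\tau$ through any angle smaller than $\pi/2$.

\begin{prop}\label{prop:conf}
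Let $(\sigma,p,V)$ range over a compact set on which $\sigma\notin(-\infty,0]$. For small $\eps>0$, the solutions holomorphic at $x=\eps$ are the multiples of a solution $y_\eps$ with $y_\eps(\eps)=1$. As $\eps\to0$, $y_\eps\to y_0$ locally uniformly on $\C\setminus(-\infty,0]$, uniformly in the parameters.
\end{prop}

\begin{proof}
For small $\eps$, the exponent $\xi=p-\sigma/\eps$ is not in $[0,\infty)$, so we may take $y_\eps=\Gamma(1-\xi)F$. For the convergence, it is enough to consider a sequence along which $\eps\to0$ and the parameters converge. Let $\sigma_*$ be the limit of $\sigma$ and $\beta=-\frac12\arg\sigma_*$. Then $|\beta|<\pi/2$ and $\Re(\sigma_*e^{i\beta})>0$. On the half-line $\tau=-T-te^{i\beta}$, $t\ge0$, Equation~\eqref{eq:tau} reads
\[
y_{tt}-gy_t+hy=0,\qquad g=2e^{i\beta}(\sigma-px),\quad h=e^{2i\beta}\Delta V .
\]
By~\eqref{eq:flat}, for $T$ large and far enough along the sequence, $\Re g\ge c>0$ and $|h|\le C(T+t\cos\beta)^{-2}$, with $c,C$ independent of $T$. A solution with $y\to1$ and $y_t$ bounded as $t\to\infty$ therefore satisfies
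\begin{equation}\label{eq:volt}
y_t(t)=\int_t^\infty e^{-\int_t^{u}g}\,h(u)y(u)\,du,\qquad y(t)=1-\int_t^\infty y_t(u)\,du .
\end{equation}

The image of the half-line under $x_\eps$ starts on the real axis, stays in $\Re x>0$ and tends to $\eps$. As $y_\eps$ is holomorphic in $\Re x>0$, it satisfies~\eqref{eq:volt}. So does $y_0$ for the limiting parameters, since then $\arg x\to\frac12\arg\sigma_*$.

The integral operator defined by~\eqref{eq:volt} has norm at most $c^{-1}\int|h|$ on $L^\infty(0,\infty)$. Fix $T$ so that this is less than $1/2$. By dominated convergence, each term of the Neumann series converges pointwise along the sequence, and hence so do $y(0)$ and $y_t(0)$. Thus the Cauchy data of $y_\eps$ at $x_\eps(-T)$ converge to those of $y_0$ at $1/T$. We conclude by continuous dependence away from the singular points.
\end{proof}

\section{Away from the half-line}\label{sec:away}

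\subsection{Large angular momenta}
Proposition~\ref{prop:conf} deals with bounded $\lambda$. To treat all angular modes at once, we need the following result. It assumes no relation between the sizes of $\eps$ and $\lambda$.

\begin{prop}\label{prop:large}
Let $\cK\subset\Qd\setminus\ray$ be compact and let $C_0>0$. There are $\eps_0,\lambda_*>0$ such that $y_\infty$ does not extend holomorphically to $x=\eps$ whenever
\[
0<\eps<\eps_0,\qquad\omega\in\cK,\qquad\Re\lambda>\lambda_*,\qquad|\Im\lambda|<C_0 .
\]
\end{prop}

The idea is that $y_\infty$ is almost an eigenvector of the monodromy around both horizons. If it were holomorphic at $\eps$, it would be almost an eigenvector of the monodromy around $-\eps$ alone, with an impossible eigenvalue.

\begin{proof}
Write $y=y_\infty$, $N=\sqrt{\Re\lambda}$ and $\eta=A(\eps+1/N)$. The constant $A\ge2$ is fixed in Step~3, after which $\eps$ and $1/N$, hence $\eta$, are taken small. Constants $c,C$ depend only on $\cK,C_0,s,m$. For $\Re\chi\ge\log\eta$, put
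\[
x=e^\chi+\tfrac14\eps^2e^{-\chi},\qquad D=\frac{dx}{d\chi}=e^\chi-\tfrac14\eps^2e^{-\chi}.
\]
Then $D^2=\Delta$, and $|x|$ and $|D|$ are comparable to $e^{\Re\chi}$. The function $y$ extends from $|\Im\chi|<\pi$ to this half-plane, where
\[
y_{\chi\chi}+by_\chi+Vy=0,\qquad b=\frac{(1-2p)x+2\sigma}{D}.
\]
The coefficients are $2\pi i$-periodic, $|b|\le C(1+e^{-\Re\chi})$, and
\begin{equation}\label{eq:period}
\int_{\chi}^{\chi+2\pi i}b\,d\chi=\oint\frac{(1-2p)x+2\sigma}{\Delta}\,dx=2\pi i(1-2p).
\end{equation}

\smallskip\noindent\emph{Step 1: from infinity to $\Re\chi=0$.}
Let $\phi=\frac\pi2-\arg\omega\in(0,\pi)$. On the half-line $\chi=t+i\phi$, $t\ge0$, we have $V=-\Lambda^2+O(\Lambda)$ with $\Lambda=(N^2+|\omega|^2e^{2t})^{1/2}$. Thus $\tilde Z=-y_\chi/(\Lambda y)$ satisfies
\[
\tilde Z_t=\Lambda(\tilde Z^2-1)+O(1+|\tilde Z|),\qquad \tilde Z\to1\quad(t\to\infty).
\]
If $C_1$ is large, and then $N$ is large, the derivative of $|\tilde Z-1|$ is positive on the circle $|\tilde Z-1|=C_1/N$. So $\tilde Z$ cannot leave the corresponding disc as $t$ decreases, and $\tilde Z(0)=1+O(1/N)$.

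\smallskip\noindent\emph{Step 2: once around both horizons.}
For $\log\eta\le\Re\chi\le0$, set $Z=-y_\chi/(Ny)$. Then $Z(i\phi)=1+O(1/N)$ and
\begin{equation}\label{eq:ric}
Z_\chi=N(Z^2-1)-bZ+\frac{V+N^2}{N},\qquad V+N^2=O(1).
\end{equation}
Along a segment $\chi=\chi_0-te^{i\beta}$ with $|\beta|\le\pi/4$, and as long as $|Z-1|\le1/4$, this gives
\begin{equation}\label{eq:barrier}
\frac{d}{dt}|Z-1|\le-N|Z-1|+C(1+|b|).
\end{equation}
Every point of the rectangle $-10\le\Re\chi\le-8$, $|\Im\chi|\le\pi+1$ is reached from $i\phi$ by such a segment. Hence $Z=1+O(1/N)$ on this rectangle. By Cauchy's inequality, $Z_\chi=O(1/N)$ on the segment joining $-9-i\pi$ to $-9+i\pi$. There, \eqref{eq:ric} yields $y_\chi/y=-N-b/2+O(1/N)$. Using~\eqref{eq:period} and $\Re(2\pi ip)=-4\pi\Re\omega$, we obtain
\[
\Bigl|\frac{y(-9+i\pi)}{y(-9-i\pi)}\Bigr|=e^{-4\pi\Re\omega}\bigl(1+O(1/N)\bigr).
\]

\smallskip\noindent\emph{Step 3: towards the inner horizon.}
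The functions $Z^\pm(t)=Z(-t\pm i\pi)$, $9\le t\le\log(1/\eta)$, solve the same Riccati equation, in which $|b|\le C/\eta\le CN/A$. We fix $A$ large. Then~\eqref{eq:barrier} keeps $|Z^\pm-1|\le1/4$, and
\[
(Z^+-Z^-)_t=-\bigl(N(Z^++Z^-)-b\bigr)(Z^+-Z^-),\qquad\Re\bigl(N(Z^++Z^-)-b\bigr)\ge N .
\]
Therefore $|Z^+-Z^-|\le CN^{-1}e^{-N(t-9)}$. In particular, the logarithm of the ratio $y(-t+i\pi)/y(-t-i\pi)$ varies by $O(1/N)$. Let $Y^\pm$ be the values of $(y,y_\chi/N)$ at $\chi=\log\eta\pm i\pi$. They are the Cauchy data of $y$ on the two sides of the negative axis at $x_b=-\eta-\eps^2/(4\eta)$. We have shown that, for some $q\in\C$,
\begin{equation}\label{eq:almost}
|Y^+-qY^-|\le C(e^9\eta)^N|Y^-|,\qquad|q|=e^{-4\pi\Re\omega}\bigl(1+O(1/N)\bigr).
\end{equation}

\smallskip\noindent\emph{Step 4: once around the inner horizon.}
We have $x_b=x_\eps(T)$ with $T=\frac2\eps\operatorname{artanh}\frac{\eps}{2\eta}\ge1/\eta$. Since $(x-\eps)/(x+\eps)=e^{2\eps\tau}$, each path $\tau=T\pm it$, $0\le t\le\pi/\eps$, describes a circle through $x_b$ that surrounds $-\eps$ but not $\eps$. On it, $|x|\le2\eta$ and
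\[
\int_0^{\pi/\eps}|\Delta|\,dt=\int_0^{\pi/\eps}\frac{\eps^2\,dt}{\sinh^2\eps T+\sin^2\eps t}=\frac{\pi\eps}{\sinh\eps T\cosh\eps T}\le\pi\eta .
\]
By~\eqref{eq:tau}, any solution $u$ satisfies $u_{tt}+gu_t=\Delta Vu$ along this path, with $g=\pm2i(\sigma-px)$. Because $\cK$ avoids $\ray$, $|\Im\sigma|$ is bounded below for small $\eps$. We can thus choose the sign so that $\Re g\ge c>0$. The quantity $E=(c+N\eps)|u|+|u_t|$ then obeys
\[
E_t\le\Bigl(N\eps+\frac{CN^2|\Delta|}{c+N\eps}\Bigr)E .
\]
The integral of the bracket is at most $\pi N+CN^2\eta/(c+N\eps)\le CAN$. At both ends of the path, $|u_t|=|D||u_\chi|$ is comparable to $A(1+N\eps)|u_\chi/N|$. Hence the monodromy $\Mon$ along the path, acting on the Cauchy data $(u,u_\chi/N)$, satisfies $\|\Mon\|\le e^{C_AN}$, with $C_A$ independent of $\eps$ and $N$. One of its eigenvalues is $1$, since $0$ is an exponent at $-\eps$. The other is $\mu=\det\Mon=e^{-\int g}$, and $|\mu|\le e^{-c\pi/\eps}$.

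\smallskip\noindent\emph{Step 5: conclusion.}
Suppose that $y$ is holomorphic at $\eps$. It is then single-valued on $\C\setminus(-\infty,-\eps]$, so $\Mon$ maps one of the vectors $Y^\pm$ to the other. By~\eqref{eq:almost}, there are $Y\neq0$ and $q'\in\{q,1/q\}$ with $|(\Mon-q')Y|\le C(e^9\eta)^N|Y|$. The Cayley--Hamilton theorem gives
\[
(q'-1)(q'-\mu)Y=-(\Mon+q'-1-\mu)(\Mon-q')Y,
\]
whence $|q'-1||q'-\mu|\le C(e^{C_A+9}\eta)^N$. The right-hand side tends to $0$ as $\eps\to0$ and $N\to\infty$. The left-hand side does not, because $\mu\to0$ and $|q'|$ stays away from $0$ and from $1$. This is a contradiction.
\end{proof}

\subsection{Convergence of the damped modes}

\begin{prop}\label{prop:damped}
Every point of $\Qd\setminus\ray$ is the centre of a disc on which, for all small $\eps\ge0$, $\QNF_\eps$ is the zero set of a holomorphic function $\mathcal F_\eps$. Moreover $\mathcal F_0\not\equiv0$ and $\mathcal F_\eps\to\mathcal F_0$ uniformly.
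\end{prop}

\begin{proof}
Let $\cK\subset\Qd\setminus\ray$ be a closed disc centred at the point, and let $\mathcal S$ be the component of $\{\Re\omega>0,\ \Re\omega\ne m/2\}$ containing it. Choose $C$ with $\cK\subset\{|\omega|<C\}$. By Lemma~\ref{lem:ang}, there is $C_0$ such that $|\Im\lambda|<C_0$ on the spectrum of $\cA(c)$ for $|c|<C$.

By Proposition~\ref{prop:conf}, $\cW[y_\eps]\to\cW[y_0]$ locally uniformly in $(\omega,\lambda)\in\mathcal S\times\C$. The limit is not identically zero, by Theorem~\ref{th:TdC}. For small $\eps>0$, Proposition~\ref{prop:large} shows that $\cW[y_\eps]$ has no zero with $\omega\in\operatorname{int}\cK$, $\Re\lambda>\lambda_*$ and $|\Im\lambda|<C_0$. By Hurwitz's theorem, the same holds for $\eps=0$. Take $L$ large with $L^2>\lambda_*$ and set
\[
\mathcal F_\eps(\omega)=\prod_{P_L(a\omega,\lambda)=0}\cW[y_\eps](\omega,\lambda).
\]
This symmetric function of the roots is holomorphic in $\omega$ and converges to $\mathcal F_0$. Its zeros in $\operatorname{int}\cK$ are the quasinormal frequencies. Finally, $\mathcal F_0$ is holomorphic on the convex set $\mathcal S\cap\{|\omega|<C\}$ and does not vanish at its real points, again by Theorem~\ref{th:TdC}.
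\end{proof}

\section{Near the half-line}\label{sec:near}

In this section $m\ge1$.

\subsection{Overall strategy}
Proposition~\ref{prop:conf} does not apply near $\ray$, where $\sigma$ is close to the negative axis. After reflection, however, it applies at the inner horizon. We therefore build the ingoing solution from the inner horizon.

\begin{lem}\label{lem:exact}
Let $(\sigma,p,V)$ range over a compact set on which $\Re\sigma<0$. For small $\eps>0$, there is a unique solution that is holomorphic at $-\eps$ and equal to $1$ there. Let $y_\eps^\pm$ be its continuations to $x>\eps$ through the half-planes $\pm\Im x>0$.
\begin{enumerate}
\item As $\eps\to0$, $y_\eps^\pm\to y_0^\pm$, locally uniformly in $x$ and uniformly in the parameters.
\item If $y_\eps^+$ and $y_\eps^-$ are linearly independent, the solutions holomorphic at $\eps$ are the multiples of $y_\eps^--e^{2\pi i\xi}y_\eps^+$.
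\end{enumerate}
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:conf} after the reflection in~\eqref{eq:sym}. Near the negative axis, our solution converges to the one that tends to $1$ as $x\to0^-$. By fact~(c) of Section~\ref{sec:def}, this limit is $y_0^\pm$ on $\arg x=\pm\pi$. This proves (1).

Let $\Mon$ be the anticlockwise monodromy around $\eps$. Then $\Mon y_\eps^+=y_\eps^-$ and $(\Mon-1)(\Mon-e^{2\pi i\xi})=0$. So $u=y_\eps^--e^{2\pi i\xi}y_\eps^+$ is single-valued near $\eps$. For small $\eps$ we have $\Re\xi>0$, so $u$ is bounded there, hence holomorphic. If $y_\eps^\pm$ are independent, then $u\ne0$ and $\Mon$ is not the identity. Thus $u$ spans the single-valued solutions.
\end{proof}

In case (2), the quasinormal frequencies are exactly the solutions of
\begin{equation}\label{eq:quant}
\boxed{\ \cW[y_\eps^-]=e^{2\pi i\xi}\,\cW[y_\eps^+].\ }
\end{equation}
We now study the neighbourhood of $\omega=m/2$, by comparison with explicit equations on either side of the region where~\eqref{eq:main} is almost dilation invariant. This will also show that $y_0^\pm$ are in general independent.

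\subsection{The model equation}
Fix $\ell\ge\max(m,|s|)$. For the rest of this section, $\lambda=\lambda_\ell(a\omega)$. Define $\nu$ by
\begin{equation}\label{eq:nu}
\nu^2=\lambda_\ell(m/2)-m^2,\qquad\text{with either }\ \nu\ge0\ \text{ or }\ \nu=-i\delta,\ \delta>0 .
\end{equation}
Both cases occur. The first holds for large $\ell$. The second holds for $\ell=m\ge\max(2,|s|)$: in the ground state $(1-\cos\theta)^{(m+s)/2}(1+\cos\theta)^{(m-s)/2}$ of $\cA(0)$, the mean of $s\cos\theta$ is non-positive, so the min-max principle gives $\nu^2\le-\frac34m^2+m+\frac14<0$.

Put $p_0=s+im$ and $h_\pm=\frac12-p_0\pm\nu$. None of the four numbers $\frac12\pm s\pm\nu-im$, which include $h_\pm$, is an integer. Indeed, their imaginary part is $-m$ if $\nu$ is real, and their real part lies in $\frac12+\Z$ otherwise. For $\rho>0$, set $\gamma(\rho)=0$ if $\nu\ge0$. If $\nu=-i\delta$, set
\begin{equation}\label{eq:gamma}
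\gamma(\rho)=(-2im\rho)^{2\nu}\,\frac{\Gamma(-2\nu)^2}{\Gamma(2\nu)^2}\prod_\pm\frac{\Gamma(\frac12\pm s+\nu-im)}{\Gamma(\frac12\pm s-\nu-im)},
\end{equation}
with $\arg(-i)=-\pi/2$. The model equation is
\begin{equation}\label{eq:model}
\frac{1}{\Gamma(\frac12+\nu-z)}-\frac{\gamma(\eps)}{\Gamma(\frac12-\nu-z)}=0 .
\end{equation}
If $\nu\ge0$, its roots are $z_n(\eps)=n+\frac12+\nu$, $n\ge0$, and they are simple.

\begin{lem}\label{lem:roots}
Let $\nu=-i\delta$. Then
\[
|\gamma|=e^{-\pi\delta}\,\frac{\cosh\pi(m-\delta)}{\cosh\pi(m+\delta)}<e^{-2\pi\delta}.
\]
Equation~\eqref{eq:model} has exactly one root $z_n(\eps)$ in each strip $n<\Re z<n+1$, $n\ge0$, and no other root. The roots are simple. Their imaginary parts are bounded and their mutual distances are bounded below, uniformly in $n$ and $\eps$. Each $z_n$ is periodic in $\log\eps$, with period $\pi/\delta$, and describes a Jordan curve surrounding $n+\frac12+\nu$.
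\end{lem}

\begin{proof}
See Appendix~\ref{app:roots}.
\end{proof}

\subsection{First comparison: the far region}
We use an elementary lemma on asymptotic integration, proved in Appendix~\ref{app:asym}.

\begin{lem}\label{lem:asym}
Let $L_j\to\infty$, and let $w_j\in C^2([t_0,L_j])$ satisfy
\[
|w_j''-\nu^2w_j|\le Ce^{-t}\bigl(|w_j|+|w_j'|\bigr).
\]
Suppose that $w_j\to w$ in $C^2_{\mathrm{loc}}([t_0,\infty))$. There are constants $A_\pm$ such that the following expansions hold, both for $(w,w')(t)$ as $t\to\infty$ and for $(w_j,w_j')(t)$ at $t=L_j$ as $j\to\infty$:
\[
\begin{cases}
e^{\nu t}\bigl(A_+(1,\nu)+o(1)\bigr)&\text{if }\nu>0,\\
\bigl(A_+t+o(t),\ A_++o(1)\bigr)&\text{if }\nu=0,\\
A_+e^{\nu t}(1,\nu)+A_-e^{-\nu t}(1,-\nu)+o(1)&\text{if }\nu=-i\delta .
\end{cases}
\]
\end{lem}

We say that a function $Y(X)$ has \emph{amplitudes} $\alpha_\pm$ if $X^{1/2-p_0}Y$, as a function of $t=\log X$, has such an expansion with
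\[
A_\pm=\alpha_\pm\,2^{h_\mp}\,\frac{\Gamma(\pm2\nu)}{\Gamma(h_\pm)} .
\]
If $\nu\ge0$, only $\alpha_+$ is defined, and the products $\gamma\alpha_-$ below are zero. If $\nu=0$, the factor $\Gamma(2\nu)$ is omitted, here and in~\eqref{eq:B}.

\begin{prop}\label{prop:match}
There is a nowhere vanishing function $\mathcal N(\rho)$ with the following property. Let $\rho_j\to0$, $0\le\eps_j\le\rho_j$ and $\omega_j=m/2+O(\rho_j)$. Let $u_j$ be solutions of the corresponding equations~\eqref{eq:main} such that $u_j(\rho_jX)$ converges in $C^2_{\mathrm{loc}}([2,\infty))$ to a function with amplitudes $\alpha_\pm$. Then
\[
\cW[u_j]=\mathcal N(\rho_j)\bigl(\alpha_+-\gamma(\rho_j)\alpha_-+o(1)\bigr).
\]
\end{prop}

\begin{proof}
We drop the index $j$. The numbers $\eps$, $\sigma$, $p-p_0$ and $V(0)-(p_0-\frac12)^2+\nu^2$ are all $O(\rho)$. For any solution $y$, the function $w=x^{1/2-p_0}y$ therefore satisfies
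\begin{equation}\label{eq:throat}
(x\partial_x)^2w-\nu^2w=O(\rho/x)\,x\partial_xw+O(x+\rho/x)\,w,\qquad2\rho\le x\le1 .
\end{equation}
Let $w$ and $w_\infty$ correspond to $u$ and $y_\infty$. Lemma~\ref{lem:asym} applies to $\rho^{p_0-1/2}w$ on $[2\rho,\sqrt\rho]$, in the variable $t=\log(x/\rho)$.

It also applies to $w_\infty$ on $[\sqrt\rho,1]$, in the variable $t=-\log x$. Indeed, $y_\infty$ converges to the outgoing solution for $\eps=0$, $\omega=m/2$. For these values, $x^{1-p_0}y$ solves
\[
f''+\Bigl(\frac{m^2}4+\frac{m(m+is)}x+\frac{1/4-\nu^2}{x^2}\Bigr)f=0 .
\]
So the limit of $w_\infty$ is a non-zero multiple of $x^{-1/2}W_{im-s,\nu}(-imx)$, where $W$ is Whittaker's function. By~\cite[\S13.14(iii)]{DLMF}, its coefficients in Lemma~\ref{lem:asym} are, up to a common non-zero constant,
\begin{equation}\label{eq:B}
B_\pm=(-im)^{\mp\nu}\frac{\Gamma(\pm2\nu)}{\Gamma(\frac12+s\pm\nu-im)}\neq0 .
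\end{equation}

The quantity $x(ww_\infty'-w'w_\infty)$ equals $\cW[u]$ at $x=1$. By~\eqref{eq:throat} and Abel's formula, it changes by a factor $1+O(\sqrt\rho)$ between $x=1$ and $x=\sqrt\rho$. At the latter point, it is a non-zero constant times $\rho^{1/2-p_0}$ times
\[
\rho^{-\nu}\bigl(A_+B_++o(1)\bigr),\qquad|\log\rho|\bigl(A_+B_++o(1)\bigr),\qquad A_+B_+\rho^{-\nu}-A_-B_-\rho^{\nu}+o(1),
\]
for $\nu>0$, $\nu=0$ and $\nu=-i\delta$ respectively. Inserting the values of $A_\pm$ and $B_\pm$ gives the result, with $\gamma$ as in~\eqref{eq:gamma}.
\end{proof}

\subsection{Second comparison: the near region}
After the dilation $x=\rho X$, the limit of~\eqref{eq:main} is
\[
(X^2-\hat\eps^2)Y''+2\bigl((1-p_0)X+\hat\sigma\bigr)Y'+h_+h_-Y=0,
\]
where $\hat\eps=\lim\eps/\rho$ and $\hat\sigma=\lim\sigma/\rho$. We need two cases.

If $\hat\eps=1$ and $\hat\sigma=-z$, the solution $F$ of Section~\ref{sec:def} is the regularised hypergeometric function $\mathbf F\bigl(h_-,h_+;1-p_0-z;\frac{1-X}2\bigr)$. It is not identically zero, since $h_\pm\notin\Z$. By~\cite[\S15.8]{DLMF}, its amplitudes are
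\begin{equation}\label{eq:amp1}
\alpha_\pm=1/\Gamma(\tfrac12\pm\nu-z).
\end{equation}

If $\hat\eps=0$ and $\hat\sigma=e^{i\vartheta}$ with $|\vartheta|\le\pi$, the solution described in fact~(c) is
\[
Y_\vartheta=\zeta^{h_-}U(h_-,1-2\nu,\zeta),\qquad\zeta=2e^{i\vartheta}/X,
\]
where $U$ is Kummer's function of the second kind. By~\cite[\S13.2(iii)]{DLMF}, its amplitudes are $\alpha_\pm=e^{i\vartheta h_\mp}$. For any value $\gamma_*$ of the function $\gamma$, we then have
\begin{equation}\label{eq:J}
J(\vartheta):=\alpha_+-\gamma_*\alpha_-=e^{i\vartheta h_-}\bigl(1-\gamma_*e^{2i\nu\vartheta}\bigr)\ne0,
\end{equation}
because $|\gamma_*e^{2i\nu\vartheta}|<1$ by Lemma~\ref{lem:roots}. Moreover, $Y_\pi$ and $Y_{-\pi}$ are linearly independent. Indeed, by the continuation formula for $U$ and its Wronskian with Kummer's first solution~\cite[\S13.2(ii),(vi)]{DLMF}, their Wronskian is a non-zero multiple of $1/(\Gamma(h_+)\Gamma(h_-))$.

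\begin{prop}\label{prop:extreme}
Let $\eps=0$. If $\omega\ne m/2$ is close enough to $m/2$, then $\cW[y_0]\ne0$ for $\omega\notin\ray$. For $\omega\in\ray$ close enough to $m/2$, $\cW[y_0^\pm]\ne0$ and $y_0^\pm$ are linearly independent.
\end{prop}

\begin{proof}
Consider a sequence $\omega\to m/2$ and put $\rho=|\sigma|$. After extraction, $\arg\sigma\to\vartheta\in[-\pi,\pi]$ and $\gamma(\rho)\to\gamma_*$. By continuous dependence on the coefficients, the dilated solution converges to $Y_\vartheta$. The claims follow from Proposition~\ref{prop:match}, from~\eqref{eq:J} and from the independence of $Y_{\pm\pi}$.
\end{proof}

For $\eps>0$, we use the variable $z$ defined by
\[
\omega=\frac m2-i\kappa z .
\]
By~\eqref{eq:param} and~\eqref{eq:xi}, we have, uniformly in $z$,
\begin{equation}\label{eq:zsigma}
\frac\sigma\eps=-\frac z{1+\eps}+O(\eps),\qquad\xi=p_0+z+O(\eps).
\end{equation}

\begin{prop}\label{prop:seq}
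Let $\eps_j>0$ and $z^j\in\C$ satisfy $\eps_j\to0$ and $\eps_jz^j\to0$. After extraction of a subsequence, there is an entire function $E\not\equiv0$, all of whose zeros are simple, with the following property. On every bounded disc in the variable $z-z^j$, for large $j$, each of the two sets
\[
\{z:\ \omega\text{ is a quasinormal frequency attached to }\lambda_\ell\},\qquad\{z_n(\eps_j):\ n\ge0\}
\]
is the zero set of a holomorphic function that converges uniformly to $E$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:match} along arbitrary convergent sequences of values of $z-z^j$. Since $\mathcal N$ depends only on $\rho$, the resulting limits are locally uniform in this variable. After extraction, one of three cases occurs.

\smallskip\noindent\emph{Case 1: $z^j$ converges.}
Take $\rho_j=\eps_j$ and assume that $\gamma(\rho_j)$ converges. By~\eqref{eq:zsigma}, $F(\eps_jX)$ converges to the hypergeometric function above. In particular $F\not\equiv0$ for large $j$, and the quasinormal frequencies are the zeros of $\cW[F]/\mathcal N(\rho_j)$. By~\eqref{eq:amp1}, this function has the same limit as the left-hand side of~\eqref{eq:model}. The zeros of the limit are simple, by Lemma~\ref{lem:roots} if $\nu$ is imaginary.

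\smallskip
In the other cases $|z^j|\to\infty$. We take $\rho_j=\eps_j|z^j|$ and assume that $\gamma(\rho_j)\to\gamma_*$ and $-z^j/|z^j|\to e^{i\vartheta}$. Then $\eps_j/\rho_j\to0$ and $\sigma/\rho_j\to e^{i\vartheta}$.

\smallskip\noindent\emph{Case 2: $|\vartheta|<\pi$.}
Apply Proposition~\ref{prop:conf} to the dilated equation. The solution holomorphic at the horizon converges to $Y_\vartheta$, and $J(\vartheta)\ne0$. So the disc contains no quasinormal frequency for large $j$. Nor does it contain any $z_n$, as these stay within a bounded distance of the positive axis. We take $E=1$.

\smallskip\noindent\emph{Case 3: $e^{i\vartheta}=-1$.}
Apply Lemma~\ref{lem:exact} to the dilated equation; dilation does not change $\xi$. The two solutions converge to $Y_{\pm\pi}$, so they are independent for large $j$ and~\eqref{eq:quant} applies. After division by $\mathcal N(\rho_j)$, it reads
\begin{equation}\label{eq:case3}
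J(-\pi)+o(1)-e^{2\pi i(p_0+z)}\bigl(J(\pi)+o(1)\bigr)=0 .
\end{equation}
If $|\Im z^j|\to\infty$, one of the two terms dominates. Both sets are then eventually absent from the disc, and we take $E=1$.

Otherwise we may assume that $z^j-n_j$ converges, for some even integers $n_j$. By~\eqref{eq:J},
\[
J(-\pi)-e^{2\pi i(p_0+z)}J(\pi)=-2i\,e^{i\pi(p_0+z)}E_*(z),\qquad E_*(z)=\cos\pi(z-\nu)-\gamma_*\cos\pi(z+\nu).
\]
Thus~\eqref{eq:case3} is equivalent to $E_*(z)+o(1)=0$. The zeros of $E_*$ are simple, because $J(\pm\pi)\ne0$. On the other hand, the reflection formula turns~\eqref{eq:model} into
\[
\cos\pi(z-\nu)-\gamma(\eps_j)\frac{\Gamma(\frac12+\nu+z)}{\Gamma(\frac12-\nu+z)}\cos\pi(z+\nu)=0 .
\]
By Stirling's formula, the ratio of Gamma functions is $|z^j|^{2\nu}(1+o(1))$. Since $\gamma(\eps_j)|z^j|^{2\nu}=\gamma(\rho_j)$, this equation also has the form $E_*(z)+o(1)=0$. As $E_*$ is $2$-periodic, we may take for $E$ its translate by $\lim(z^j-n_j)$.
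\end{proof}

\section{The full spectrum in the extreme limit}\label{sec:full}

We now assemble these results, beginning at the end point of $\ray$.

\subsection{Zero-damped modes}

\begin{thm}\label{th:zdm}
Let $s\in\Z$, $m\ge1$ and $\ell\ge\max(m,|s|)$. Let $\nu$ be given by~\eqref{eq:nu}, and let $z_n(\eps)$, $n\ge0$, be the roots of~\eqref{eq:model}. For every sufficiently small $\eta>0$, there is $r_0>0$ such that the following holds for $0<\eps<r_0$.
\begin{enumerate}
\item For each $n\ge0$ with $\kappa n<r_0$, exactly one quasinormal frequency $\omega_n$ attached to $\lambda_\ell$ satisfies
\begin{equation}\label{eq:zdm}
\Bigl|\omega-\frac m2+i\kappa z_n(\eps)\Bigr|<\eta\kappa .
\end{equation}
\item Every quasinormal frequency attached to $\lambda_\ell$ with $|\omega-m/2|<r_0$ satisfies~\eqref{eq:zdm} for some $n\ge0$.
\end{enumerate}
In particular, if $\nu\ge0$, then
\[
\omega_n=\frac m2-i\kappa\Bigl(n+\frac12+\nu\Bigr)+o(\kappa)\qquad\text{as }\eps\to0,\ \kappa n\to0 .
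\]
If $\nu=-i\delta$, then for each fixed $n$ the limit points of $i(\omega_n-m/2)/\kappa$ as $\eps\to0$ form a Jordan curve surrounding $n+\frac12-i\delta$.

For $\eps=0$, some neighbourhood of $m/2$ contains no quasinormal frequency attached to $\lambda_\ell$.
\end{thm}

\begin{proof}
Let $\eta$ be less than half the lower bound for the distances between the $z_n$. If (1) fails for every $r_0$, there are $\eps_j\to0$ and $n_j$ with $\eps_jn_j\to0$ for which the number of frequencies satisfying~\eqref{eq:zdm} is not one. Apply Proposition~\ref{prop:seq} with $z^j=z_{n_j}(\eps_j)$. By Hurwitz's theorem applied to the second set, the only zero of $E$ in the closed disc of radius $\eta$ is the origin. This zero is simple. Hurwitz's theorem applied to the first set then gives exactly one frequency in the disc for large $j$, a contradiction.

If (2) fails, let $z^j$ correspond to the offending frequencies. Then $E(0)=0$, so some $z_n(\eps_j)$ is at distance $o(1)$ from $z^j$. This is again a contradiction. The remaining statements follow from Lemma~\ref{lem:roots} and Proposition~\ref{prop:extreme}.
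\end{proof}

\subsection{Along the half-line}
Let $m\ge1$ and $\omega_*\in\ray$, and let $\lambda_*$ now denote an eigenvalue of $\cA(\omega_*)$. We call the pair $(\omega_*,\lambda_*)$ \emph{regular} if $\lambda_*$ is algebraically simple and if, at this pair, $\cW[y_0^+]\cW[y_0^-]\ne0$ and $y_0^\pm$ are linearly independent. The eigenvalue then extends to a holomorphic branch $\lambda(c)$, and near $\omega_*$ we can fix a holomorphic logarithm
\[
G(\omega)=\log\frac{\cW[y_0^+]}{\cW[y_0^-]}\bigl(\omega,\lambda(\omega)\bigr).
\]
This function depends only on the extreme black hole.

\begin{thm}\label{th:ladder}
Let $s\in\Z$ and $m\ge1$. Every bounded set contains only finitely many pairs $(\omega_*,\lambda_*)$ that are not regular.

Given a regular pair, let $\mathbb D$ be a small enough disc centred at $\omega_*$, and let $\eps>0$ be small. The quasinormal frequencies in $\mathbb D$ attached to $\lambda(a\omega)$ can be labelled by distinct integers $k$ so that, uniformly in $k$,
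\[
\omega^{(k)}=m\Omega-i\kappa k+\frac{\kappa}{2\pi}\,G\Bigl(\frac m2-i\kappa k\Bigr)+o(\kappa).
\]
Every $k$ for which $m/2-i\kappa k$ lies in the concentric disc of half the radius occurs.
\end{thm}

\begin{proof}
Fix $C$ and $L$ as in Lemma~\ref{lem:ang}. Multiply the discriminant of $P_L(\omega,\cdot)$ by
\[
\prod_{P_L(\omega,\lambda)=0}\cW[y_0^+]\,\cW[y_0^-]\,\bigl(y_0^+(y_0^-)'-(y_0^+)'y_0^-\bigr)(1).
\]
The result is holomorphic near $\ray\cap\{|\omega|<C\}$. It does not vanish at the points of $\ray$ close to $m/2$. Indeed, the roots of $P_L$ are there finitely many of the simple eigenvalues $\lambda_\ell(\omega)$, and Proposition~\ref{prop:extreme} applies to each. So it has finitely many zeros on $\ray\cap\{|\omega|\le C/2\}$. As $C$ and $L$ are arbitrarily large, the first claim follows.

Consider a regular pair. By Lemma~\ref{lem:exact}, on a neighbourhood of $\overline{\mathbb D}$ and for small $\eps$, the solutions $y_\eps^\pm$ are independent and
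\[
G_\eps(\omega)=\log\frac{\cW[y_\eps^+]}{\cW[y_\eps^-]}\bigl(\omega,\lambda(a\omega)\bigr)
\]
is holomorphic and converges uniformly to $G$. By~\eqref{eq:xi}, $e^{2\pi i\xi}=e^{-2\pi(\omega-m\Omega)/\kappa}$. Hence~\eqref{eq:quant} holds if and only if
\[
\omega-\frac\kappa{2\pi}G_\eps(\omega)=m\Omega-i\kappa k\qquad\text{for some }k\in\Z .
\]
The left-hand side differs from the identity by $O(\kappa)$ in $C^1(\overline{\mathbb D})$. For small $\eps$ it is therefore injective on $\mathbb D$, and its image contains the concentric disc of three quarters of the radius. Each solution satisfies $\omega=m/2-i\kappa k+O(\kappa)$, and substituting this into $G_\eps$ gives the expansion.
\end{proof}

\subsection{The limit of the spectrum}
We can now state our final theorem, in which all angular modes are taken together.

\begin{thm}\label{th:limit}
Let $s,m\in\Z$. The set $\QNF_0\cap\Qd$ has no accumulation point in $\Qd\setminus\ray$. As $\eps\to0$, the set $\QNF_\eps\cap\Qd$ converges to
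\[
\mathcal L=(\QNF_0\cap\Qd)\cup\ray
\]
in the following sense.
\begin{enumerate}
\item Every compact subset of $\Qd\setminus\mathcal L$ is disjoint from $\QNF_\eps$ for small $\eps$.
\item For every $\omega\in\mathcal L$, $\operatorname{dist}(\omega,\QNF_\eps)\to0$ as $\eps\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition~\ref{prop:damped} and Hurwitz's theorem give the first assertion, statement (1), and statement (2) for $\omega\notin\ray$. By Theorem~\ref{th:ladder}, (2) holds at every $\omega_*\in\ray$ that belongs to a regular pair. Over a bounded part of $\ray$, the roots of $P_L$ are bounded, so the same theorem shows that such points are dense in $\ray$. Since the set of points satisfying (2) is closed, it contains $\ray$.
\end{proof}

\section{Conclusion}

We have shown that the quasinormal spectrum of a nearly extreme Kerr black hole splits as predicted. One part converges to the spectrum of the extreme black hole. The other fills the half-line below the superradiant threshold. For the extreme equation alone, the direction of the cut at $m/2$ is a matter of convention; Theorem~\ref{th:limit} shows that the subextreme black holes select the vertical one.

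The analogy between a double horizon and spacelike infinity holds uniformly in the surface gravity, except near this half-line. There, the two horizons remain distinguishable through the factor $e^{2\pi i\xi}$ in~\eqref{eq:quant}, and this factor produces the zero-damped modes.

Our results concern a fixed azimuthal number, and we make no claim of uniformity in $m$. We have also left out the imaginary axis. It carries the cut due to spacelike infinity, and it is where the zero-damped modes with $m=0$ are expected to accumulate.

\appendix

\section{Expression of the radial equation}\label{app:eq}

We have $\Delta'=2x$ and $K'=2\omega r$. The substitution $R=\Delta^{-s}e^{-i\int K/\Delta}f$ removes the terms of~\eqref{eq:teuk} that are singular at $\Delta=0$, and leaves
\[
\Delta f''+2\bigl((1-s)x-iK\bigr)f'+\bigl(2i(2s-1)\omega r+(s-\tfrac12)^2-\lambda\bigr)f=0 .
\]
Since $r^2+a^2=\Delta+2x+2$, we have $K=\omega\Delta+2\omega x+i\sigma$, and so
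\[
(1-s)x-iK=(1-p)x+\sigma-i\omega\Delta .
\]
Setting $f=e^{i\omega x}y$ gives~\eqref{eq:main}, with
\[
V=\omega^2\Delta+2i\omega\bigl((1-p)x+\sigma\bigr)+2i(2s-1)\omega(1+x)+(s-\tfrac12)^2-\lambda .
\]
This agrees with~\eqref{eq:param}, because $(s-\frac12)^2+2i(2s-1)\omega=(p-\frac12)^2+4\omega^2$.

\section{Proofs of the technical results of Section~\ref{sec:near}}

\subsection{Proof of Lemma~\ref{lem:roots}}\label{app:roots}
For $s\in\Z$ and real $u$, the reflection formula gives
\[
|\Gamma(\tfrac12+s+iu)\Gamma(\tfrac12-s+iu)|=\frac\pi{\cosh\pi u}.
\]
Together with $|(-i)^{-2i\delta}|=e^{-\pi\delta}$, this yields the value of $|\gamma|$. After expanding the hyperbolic cosines, the inequality $|\gamma|<e^{-2\pi\delta}$ becomes
\[
1+2\cosh\pi\delta<e^{2\pi m}.
\]
Now $\cA(m/2)\ge\cA(0)-m^2-|s|m>-m^2$, so $\delta<\sqrt2\,m$. The inequality follows, since $e^{(2-\sqrt2)\pi m}>3$.

Put $\zeta=z-\frac12-\nu=u+iv$. The two terms of~\eqref{eq:model} have no common zero, so the equation is equivalent to
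\[
g(\zeta):=\frac{\Gamma(2i\delta-\zeta)}{\Gamma(-\zeta)}=\gamma(\eps).
\]
Euler's product formula gives
\[
|g(\zeta)|^2=\prod_{j\ge0}\frac{(j-u)^2+v^2}{(j-u)^2+(v-2\delta)^2}.
\]
If $v\ge\delta$, then $|g|\ge1$. If $v<\delta$, each factor is less than $1$ and increases with $(j-u)^2$. Including the factors with $j<0$, we obtain in that case
\begin{equation}\label{eq:lower}
|g(\zeta)|^2\ge\frac{\sin^2\pi u+\sinh^2\pi v}{\sin^2\pi u+\sinh^2\pi(v-2\delta)} .
\end{equation}
For $u\in\frac12+\Z$, the right-hand side equals $\cosh^2\pi v/\cosh^2\pi(v-2\delta)\ge e^{-4\pi\delta}$. As $v\to-\infty$, it tends to $e^{-4\pi\delta}$ uniformly in $u$. Hence, for some $v_0>0$, we have $|g|>|\gamma|$ on the lines $u\in\frac12+\Z$ and outside the strip $-v_0<v<\delta$. By the monotonicity of the factors, the same is true for all $u\le-\frac12$.

On the rectangle $|u-n|\le\frac12$, $-v_0\le v\le\delta$, with $n\ge0$, the function $g$ is holomorphic and has a single, simple zero at $n$. By Rouch\'e's theorem, it takes each value in a neighbourhood of the closed disc of radius $|\gamma|$ exactly once there. It thus has an injective holomorphic inverse on this neighbourhood, sending $0$ to $n$. Since $\gamma(\eps)=\gamma(1)\eps^{-2i\delta}$ goes round the boundary of the disc, we obtain the roots and their Jordan curves.

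Finally, the roots lie in the subset of $-v_0\le v\le\delta$ where the right-hand side of~\eqref{eq:lower} is at most $|\gamma|^2$. This set is closed and $1$-periodic, and it avoids the lines $u\in\frac12+\Z$. The roots are therefore uniformly separated.\qed

\subsection{Proof of Lemma~\ref{lem:asym}}\label{app:asym}
Let $f_j=w_j''-\nu^2w_j$. If $\nu\ne0$, write
\[
(w_j,w_j')=u_j^+e^{\nu t}(1,\nu)+u_j^-e^{-\nu t}(1,-\nu),\qquad\text{so that}\quad(u_j^\pm)'=\pm\frac{e^{\mp\nu t}}{2\nu}f_j .
\]
Duhamel's formula and Gr\"onwall's lemma give $|w_j|+|w_j'|\le Ce^{t\Re\nu}$, uniformly in $j$. Hence
\[
|(u_j^+)'|\le Ce^{-t},\qquad|(u_j^-)'|\le Ce^{(2\Re\nu-1)t},
\]
and the same bounds hold for the functions $u^\pm$ associated with $w$. By dominated convergence, $u_j^+(L_j)$ tends to $A_+=\lim_{t\to\infty}u^+(t)$. If $\nu$ is imaginary, the same argument applies to $u_j^-$. If $\nu>0$, the second bound shows that $u_j^-(t)e^{-2\nu t}\to0$ as $t\to\infty$, uniformly in $j$.

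If $\nu=0$, we use $|w_j(t)|\le|w_j(t_0)|+(t-t_0)\sup_{[t_0,t]}|w_j'|$. Gr\"onwall's lemma then shows that $w_j'$ is uniformly bounded, so $|w_j''|\le C(1+|t|)e^{-t}$. Consequently $w'$ has a limit $A_+$, and $w_j'(t)-A_+$ is uniformly small for $t$ and $j$ large. One more integration gives the expansion of $w_j$.\qed

\end{document}
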